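# Sharp rates of convergence to equilibrium for hypoelliptic SDEs driven by fractional Brownian motion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the long time behaviour of differential equations driven by a fractional Brownian motion with Hurst parameter $H\in(\frac14,1)$, or $H\in(0,1)$ when the noise is additive. We assume Hörmander's condition at a single accessible point.

First, we show that there is at most one invariant measure. Under a Lyapunov condition, solutions converge to it in total variation on path space at rate $\exp(-ct^{\min(2H,2-2H)})$. This rate is optimal for every $H\in(\frac14,1)$.

Second, if $H\le\frac12$ and the brackets of length at least two already span, the convergence is exponential. For uniformly elliptic dissipative equations, this improves the known rate $t^{-1/8+\varepsilon}$ to $\exp(-ct^{\min(1,2-2H)})$.

*Keywords:* Hörmander's condition, fractional Brownian motion, rough paths, ergodicity, coupling.

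## 1. Introduction

The subject of this article is the equation
$$dZ_t=V_0(Z_t)\,dt+\sum_{i=1}^dV_i(Z_t)\,dX^i_t,\tag{1.1}$$
where the $V_i$ are smooth vector fields on $\mathbb R^n$ and $X$ is a two-sided $d$-dimensional fractional Brownian motion (fBm) with Hurst parameter $H$. We take $H\in(\frac14,1)$ and read (1.1) as a rough differential equation. When the noise is additive, meaning that $V_1,\dots,V_d$ are constant, we allow every $H\in(0,1)$.

For $H\ne\frac12$ the solution is not Markov. In the framework of Hairer [Ha], an initial condition $\mu$ is a joint law for $Z_0$ and the past of $X$, and invariant measures are sought among such laws. Write $\Delta_t(\mu,\nu)$ for the total variation distance between the laws of the whole trajectories after time $t$ of the solutions started from $\mu$ and $\nu$. (Precise definitions are in Section 2.) Two questions arise:

1. When is there at most one invariant measure $\pi$?
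2. How fast does $\Delta_t(\mu,\pi)$ decay?

The first question was treated for elliptic equations in [Ha, HO] and for hypoelliptic equations with $H>\frac12$ in [HP1]. Hairer and Pillai [HP2, Theorem 1.2] then proved uniqueness for $H\in(\frac13,\frac12]$. They assume that Hörmander's condition holds everywhere, that the derivatives of the $V_i$ grow polynomially, and that some point can be approached from every starting point at a common time. Their argument goes through a strong Feller property and gives no rate. Their results on smooth densities were extended to $H>\frac14$ in [CHLT].

Much less is known about the second question. For nondegenerate additive noise, [Ha] gives the rate $t^{-1/8+\varepsilon}$ for $H>\frac14$ and a slower power for smaller $H$. The same rate was obtained for uniformly elliptic multiplicative noise by Fontbona and Panloup [FP] for $H>\frac12$, and by Deya, Panloup and Tindel [DPT] for $H>\frac13$.

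Faster rates have required additive noise and a nearly contractive drift. Panloup and Richard [PR] obtain $\exp(-ct^{\frac23(1-H)-\varepsilon})$ when the drift has no repulsive region. Li and Sieber [LS] obtain an exponential rate when the repulsion is small enough, and ask whether it fails beyond a finite threshold. We know of no rate for general hypoelliptic equations with $H\neq\frac12$.

Here we determine the optimal rate in the hypoelliptic setting. Set
$$\mathcal V_0=\{V_1,\dots,V_d\},\qquad \mathcal V_{k+1}=\{[V_j,U]:U\in\mathcal V_k,\ 0\le j\le d\}.$$
*Hörmander's condition* holds at $z$ if $\bigcup_{k\ge0}\mathcal V_k$ spans $\mathbb R^n$ at $z$. We say that the *derived condition* holds at $z$ if $\bigcup_{k\ge1}\mathcal V_k$ already does.

We use three assumptions, stated in Section 2.4. Assumption 1 excludes explosion. Assumption 2 asks for Hörmander's condition at one point $z_*$ that can be approached from everywhere. Assumption 3 asks for a Lyapunov function $W$; for the usual dissipative equations one can take $W(z)=\log(1+|z|)$.

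**Theorem 1.1.** *Under Assumptions 1 and 2, equation (1.1) has at most one invariant measure. Moreover, for an initial condition $\mu$, the laws of $(Z_m)_{m\in\mathbb N}$ are tight if and only if there is an invariant measure $\pi$ with $\Delta_t(\mu,\pi)\to0$.*

This contains the uniqueness statement of [HP2], with weaker hypotheses and for a larger range of $H$. Our main result is its quantitative form. Put
$$\kappa_0=\min(2H,2-2H),\qquad \kappa_1=\min(1,2-2H).$$

**Theorem 1.2.** *Under Assumptions 1–3 there is a unique invariant measure $\pi$, and there are $C,c>0$ such that, for every initial condition $\mu$ and every $t\ge0$,*
$$\Delta_t(\mu,\pi)\le C\exp(-ct^{\kappa})+\mu(W>ct)\tag{1.2}$$
*with $\kappa=\kappa_0$. If the derived condition holds at $z_*$, then (1.2) holds with $\kappa=\kappa_1$.*

In the settings of [DPT] and [Ha] we obtain the following.

**Theorem 1.3.** *Let $\mathbb E|Z_0|^r<\infty$ for some $r>0$. In each case below there is a unique invariant measure $\pi$.*

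*(a) Let $H>\frac14$. Let $V_1,\dots,V_d$ be bounded with all their derivatives and span $\mathbb R^n$ at every point. Let $|V_0(z)|\le C(1+|z|)$ and $\langle z,V_0(z)\rangle\le C-c|z|^2$. Then $\Delta_t(\mu,\pi)\le C\exp(-ct^{\kappa_1})$.*

*(b) Let $H\in(0,1)$ and $dZ=b(Z)\,dt+\sigma\,dX$, with $\sigma$ an invertible matrix. Let $b$ be $C^1$, of polynomial growth, and such that*
$$\langle b(z)-b(z'),z-z'\rangle\le C_1-C_2|z-z'|^2\tag{1.3}$$
*for some $C_1,C_2>0$. If $H>\frac12$, assume also that $Db$ is bounded. Then $\Delta_t(\mu,\pi)\le Ce^{-ct}$.*

Part (b) shows that, for $C^1$ drifts and the total variation rate, the threshold asked about in [LS] does not exist. None of the exponents above can be increased.

**Theorem 1.4.** *In each case below there are an equation satisfying Assumptions 1–3 and initial conditions $\mu,\nu$ for which the stated bound holds for all large $t$.*

*(a) For $H\in(\frac14,\frac12]$, with deterministic starting points: $\Delta_t(\mu,\nu)\ge\exp(-t^{2H}/2)$.*

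*(b) For $H>\frac12$, with deterministic starting points and the derived condition: $\Delta_t(\mu,\nu)\ge\exp(-Ct^{2-2H})$.*

*(c) For $H>\frac12$, under the hypotheses of Theorem 1.3(a): $\Delta_t(\mu,\nu)\ge\exp(-Ct^{2-2H}\log t)$.*

*(d) For every $H$, with $dZ=-Z\,dt+dX$: $\Delta_t(\mu,\nu)\ge ce^{-t}$.*

**Remark 1.** As in [Ha, DPT], the past of the noise is distributed as that of an fBm; it is not frozen. We neither use nor extend the Norris lemma and the strong Feller property of [HP2].

In the couplings of [Ha, FP, DPT], each attempt to join two solutions leaves a trace in the memory of the noise, and one must wait for it to fade. We avoid this by writing $X$ as the sum of a process $Y$, which carries all the memory and roughness, and of $N$ independent finite-dimensional Gaussian perturbations, each acting during one short time window. Both solutions use the same $Y$. Given $Y$ they are Markov chains, and each window offers a free attempt at coupling.

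The exponents come from two constraints. For $H<\frac12$ the variance of $X_t$ leaves room for only $N\asymp t^{2H}$ perturbations, unless they are loops, in which case $N\asymp t$ of them fit. The derived condition is what allows us to steer with loops. For $H>\frac12$ there is always room, but $Y$ can be unfavourable throughout $[0,t]$ with probability $\exp(-Ct^{2-2H})$.

Several ingredients have a history. Coupling for Markov chains in random environments is developed in [Ki, GR]. Deriving minorization from controllability through a finite-dimensional submersion follows [Sh]; see [KS] for bounded stationary noises. Lemma 3.1 is a form of the accessibility theorem of [SJ]. Splitting independent local pieces off a Gaussian field is familiar in percolation theory [DGRS], and Borell's inequality is applied to rough paths in [CLL].

Section 2 fixes the framework. Section 3 contains the control argument. Section 4 splits the noise and bounds the time spent outside a compact set. Theorems 1.1 and 1.2 are proved in Section 5, and Theorems 1.3 and 1.4 in Section 6.

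## 2. Preliminaries

### 2.1. Notation

The positive constants $C,c$ may change from line to line. We normalize $\|P-Q\|_{\rm TV}=\sup_A|P(A)-Q(A)|$. For a path $\omega$ on $\mathbb R$, we write $\omega^-$ for its restriction to $\mathbb R_-$ and $\theta_t\omega=\omega_{t+\cdot}-\omega_t$. Sets of translates, such as $A+r\mathcal B$ below, are analytic and hence universally measurable.

Let $\mathcal U_T$ be the space of continuous piecewise linear paths $h:[0,T]\to\mathbb R^d$ with $h(0)=0$, extended by constants to $\mathbb R$. Its elements are called *controls*. Those with $h(T)=0$ are called *loops* and form the subspace $\mathcal U_T^\circ$.

### 2.2. Rough paths

Fix $\gamma\in(\frac14,H)$. Let $\mathcal D_T$ be the Polish space obtained by closing the lifts of smooth paths starting at $0$ in the $\gamma$-Hölder rough path metric on $[0,T]$. Write $\|\mathbf x\|$ for the homogeneous Hölder norm. We identify controls with their lifts.

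Put $q=\max\{1,(H+\frac12)^{-1}\}$, so that $\gamma+1/q>1$. For an interval $I$, set
$$[h]_I=\sup_{[s,t]\subset I}|t-s|^{-\gamma}\|h\|_{q\text{-var};[s,t]}.$$
Let $\mathcal S_T$ be the completion of the smooth paths starting at $0$ under $[h]=[h]_{[0,T]}$. It contains $\mathcal U_T$ as a dense subspace.

The Cameron–Martin space $\mathcal H$ of $X$ is the completion of the smooth paths with $h(0)=0$ and compactly supported derivative under
$$\|h\|_{\mathcal H}^2=c_H\int_{\mathbb R}|\widehat{\dot h}(\xi)|^2|\xi|^{2H-1}\,d\xi.$$
It contains $\mathcal U_T$. By Lemma 2.1 below, its elements restrict to elements of $\mathcal S_T$.

We use the following standard facts from [FV2].

**(R1)** (Section 9.4.) Translation $(h,\mathbf x)\mapsto\tau_h\mathbf x$ is a jointly continuous action of $\mathcal S_T$ on $\mathcal D_T$. It extends the addition of smooth paths, and $\|\tau_h\mathbf x\|\le C(\|\mathbf x\|+[h])$. (The Hölder form follows from the variation estimates, applied on each subinterval after rescaling.)

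**(R2)** (Chapters 10 and 11.) If solutions do not explode, the solution $Z_t=\Phi_t(z,\mathbf x)$ of (1.1) and its invertible Jacobian $J_t$ are jointly continuous in $(t,z,\mathbf x)$. The map $h\mapsto\Phi_T(z,\tau_h\mathbf x)$ is $C^1$ on finite-dimensional subspaces of $\mathcal U_T$. Its derivative at $0$ is
$$D(z,\mathbf x)h=\sum_{i=1}^d\int_0^TJ_TJ_s^{-1}V_i(Z_s)\,dh^i_s.\tag{2.1}$$
(Unbounded vector fields are handled by a cutoff outside a ball containing the trajectory.)

**(R3)** (Chapter 15.) There is a Borel set $\Omega_0\subset C(\mathbb R,\mathbb R^d)$ of full measure with $\Omega_0+\mathcal H=\Omega_0$ on which the canonical lift is defined. For an interval $I$ of length $T$ with integer endpoints, the lift $\mathbf X^I(\omega)\in\mathcal D_T$ depends only on the increments of $\omega$ on $I$. For $h\in\mathcal H$, the lift $\mathbf X^I(\omega+h)$ is the translate of $\mathbf X^I(\omega)$ by the increments of $h$ on $I$. The norm of $\mathbf X^I=\mathbf X^I(X)$ has all moments, and $0$ lies in the support of the law of $\mathbf X^I$.

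For additive noise we take any $\gamma\in(0,H)$, let $\mathcal D_T$ be the closure of the smooth paths in the ordinary Hölder norm, and set $\tau_hx=x+h$. Then (R1)–(R3) are elementary.

### 2.3. Two Gaussian estimates

Let $\mathcal B$ be the unit ball of $\mathcal H$. Borell's inequality [Bo] implies that $\mathbb P(X\in A+\mathcal H)=1$ whenever $\mathbb P(X\in A)>0$, and that
$$\mathbb P(X\in A)\ge\tfrac12\quad\Longrightarrow\quad\mathbb P(X\notin A+r\mathcal B)\le e^{-r^2/2}.\tag{2.2}$$

**Lemma 2.1.** *If $I_1,\dots,I_N$ are intervals of length $T$ with disjoint interiors, then*
$$\sum_{k=1}^N[h]_{I_k}^2\le C_TN^{1-\kappa_1}\|h\|_{\mathcal H}^2.$$

*Proof.* For $H<\frac12$, $\|h\|_{\mathcal H}^2$ is a multiple of $\iint_{\mathbb R^2}|h_u-h_v|^2|u-v|^{-2-2H}du\,dv$. The embedding theorem of [FV1] gives
$$\|h\|^2_{q\text{-var};[s,t]}\le C|t-s|^{2H}\iint_{[s,t]^2}\frac{|h_u-h_v|^2}{|u-v|^{2+2H}}\,du\,dv.$$
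It remains to sum over the squares $I_k^2$.

For $H\ge\frac12$, put $p=1/(1-H)$. Hölder's inequality gives $[h]_I\le C_T\|\dot h\|_{L^p(I)}$, so the sum is at most $C_TN^{1-2/p}\|\dot h\|^2_{L^p(\mathbb R)}$. Here $1-2/p=1-\kappa_1$, and Sobolev's inequality gives $\|\dot h\|_{L^p}\le C\|h\|_{\mathcal H}$. ∎

### 2.4. Notion of solution and assumptions

Following [Ha], an *initial condition* is a probability measure $\mu$ on $\mathbb R^n\times C(\mathbb R_-,\mathbb R^d)$ whose second marginal is the law of $X^-$. To build the corresponding solution, take $(Z_0,X^-)\sim\mu$ with $Z_0$ conditionally independent of $X$ given $X^-$, and solve (1.1).

The law $\mu_t$ of $(Z_t,(\theta_tX)^-)$ is again an initial condition, and $(Z_{t+\cdot},\theta_tX)$ is the corresponding solution. We call $\mu$ *invariant* if $\mu_t=\mu$ for all $t\geq0$.

We define $\Delta_t(\mu,\nu)$ as the total variation distance between the laws of $(Z_{t+s},X_{t+s}-X_t)_{s\ge0}$ under $\mu$ and under $\nu$. Since it includes the noise, it dominates the distance used in [Ha, DPT].

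**Assumption 1.** The $V_i$ are smooth. For all $T$, $z\in\mathbb R^n$ and $\mathbf x\in\mathcal D_T$, the solution of (1.1) exists on $[0,T]$.

**Assumption 2.** Hörmander's condition holds at some point $z_*$ with the following property. For every $z$ and every neighbourhood $O$ of $z_*$, there are $t>0$ and $u\in\mathcal U_t$ with $\Phi_t(z,u)\in O$.

**Assumption 3.** There are a continuous $W:\mathbb R^n\to\mathbb R_+$ with compact sublevel sets, a continuous $f:\mathcal D_1\to\mathbb R$ and a constant $M$ such that $|f(\mathbf x)|\le M(1+\|\mathbf x\|^2)$, $\mathbb Ef(\mathbf X^{[0,1]})<0$, and
$$W(\Phi_1(z,\mathbf x))\le\max\{W(z)+f(\mathbf x),\ M(1+\|\mathbf x\|^2)\}.\tag{2.3}$$

**Remark 2.** Suppose that a continuous $\mathcal E\ge1$ with compact sublevel sets satisfies
$$\mathcal E(\Phi_1(z,\mathbf x))\le\rho\,\mathcal E(z)+C(1+\|\mathbf x\|)^p,\qquad\rho<1.\tag{2.4}$$
For $\rho'\in(\rho,1)$, the right side is at most $\max\{\rho'\mathcal E(z),C'(1+\|\mathbf x\|)^p\}$. So Assumption 3 holds with $W=\log\mathcal E$ and $f=\log\rho'$. The last term of (1.2) is then exponentially small as soon as $\mu(\mathcal E^r)<\infty$ for some $r>0$.

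## 3. Controllability and minorization

Assumptions 1 and 2 are in force throughout this section.

### 3.1. Deterministic controls

Call $u\in\mathcal U_t$ *regular at $z$* if $D(z,u)$ maps $\mathcal U_t$ onto $\mathbb R^n$. Call it *loop-regular* if $D(z,u)$ maps $\mathcal U_t^\circ$ onto $\mathbb R^n$. Since Jacobians are invertible, a concatenation of controls has either property as soon as one of its pieces does.

**Lemma 3.1.** *Some control is regular at $z_*$. Under the derived condition, some control is loop-regular at $z_*$.*

*Proof.* Let $O$ be the open set on which Hörmander's condition holds. For $u\in\mathcal U_t$, with trajectory $z_s$ starting from $z_*$, put
$$S(u)=\operatorname{span}\{J_s^{-1}V_i(z_s):s\le t,\ i\ge1\}.$$
By (2.1), the range of $D(z_*,u)$ is $J_tS(u)$. Among all controls whose trajectory ends in $O$, choose $u$ with $\dim S(u)$ maximal. Suppose that some $\varphi\neq0$ is orthogonal to $S(u)$.

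Consider all prolongations $v$ of $u$, including $u$ itself, whose trajectory stays in $O$ from time $t$ on. By maximality, $S(v)=S(u)$. Let $\mathcal N$ be the vector space of smooth fields $U$ such that $\langle\varphi,J_s^{-1}U(z_s)\rangle=0$ at the final time $s$ of every such $v$. It contains $V_1,\dots,V_d$.

Let $U\in\mathcal N$. Prolong $v$ for a short time with constant velocity $a\in\mathbb R^d$ and differentiate in time. This shows that $[V_0+\sum_ia_iV_i,U]\in\mathcal N$ for every $a$. Hence $\mathcal N$ contains every $\mathcal V_k$. Taking $v=u$ contradicts Hörmander's condition at $z_t$.

For the second claim, consider the fields $(V_0,0)$ and $(V_i,e_i)$ on $\mathbb R^{n+d}$. Their brackets are the fields $(U,0)$ with $U\in\mathcal V_k$, $k\ge1$. So under the derived condition they satisfy Hörmander's condition at $(z_*,0)$. By the first claim there is $u$ such that $h\mapsto(D(z_*,u)h,h(t))$ is onto, and this $u$ is loop-regular. ∎

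Let $E\subset\mathcal U_T$ be a linear subspace. We call a triple $(z,z',\mathbf x)$ *$E$-joinable* if there are $h,h'\in E$ such that
$$\Phi_T(z,\tau_h\mathbf x)=\Phi_T(z',\tau_{h'}\mathbf x)$$
and both $D(z,\tau_h\mathbf x)$ and $D(z',\tau_{h'}\mathbf x)$ map $E$ onto $\mathbb R^n$. We note three properties.

- The set of $E$-joinable triples is open, by (R2) and the implicit function theorem.
- It is invariant under translation of $\mathbf x$ by elements of $E$.
- Each $E$-joinable triple is $E'$-joinable for some finite-dimensional $E'\subset E$.

**Lemma 3.2.** *Let $K\subset\mathbb R^n$ be compact.*

*(a) There is an integer $T$ such that $(z,z',0)$ is $\mathcal U_T$-joinable for all $z,z'\in K$.*

*(b) Under the derived condition, there is an integer $T$ with the following property. For all $z,z'\in K$ and $x\in\mathbb R^d$, there is $u\in\mathcal U_T$ with $u(T)=x$ such that $(z,z',u)$ is $\mathcal U_T^\circ$-joinable.*

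*Proof.* Let $u_*\in\mathcal U_{t_0}$ be given by Lemma 3.1, and put $z_1=\Phi_{t_0}(z_*,u_*)$. We may assume $z_1\in K$. By the implicit function theorem, there are an open set $O\ni z_*$ and $\epsilon>0$ such that each point of $O$ can be steered exactly to $z_1$, in any time $t\in[t_0,t_0+\epsilon]$, by a regular control. In case (b), these controls can be taken loop-regular.

Since $z_1$ can be steered into $O$, it can be steered to itself in every time belonging to some nontrivial interval. By concatenation, it can be steered to itself in every time $t\ge t_1$, for some $t_1$. By compactness, every $z\in K$ can be steered into $O$ in a time bounded by some $t_2$.

Fix an integer $T_0\ge t_0+t_1+t_2$. Every $z\in K$ is then steered to $z_1$ in time exactly $T_0$ by a regular control $u_z$. This proves (a).

In case (b), $u_z$ is loop-regular. It can therefore be corrected by a small loop so as to serve any starting point near $z$. By compactness we may assume that $|u_z(T_0)|\le R$ for all $z\in K$.

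Put $v=u_{z_1}$. The map $h\mapsto(\Phi_{T_0}(z_1,v+h),h(T_0))$ is a submersion at $0$. So there is $\epsilon'>0$ such that, for each $|y|\le\epsilon'$, some control $v_y$ steers $z_1$ to itself in time $T_0$ and has $v_y(T_0)=v(T_0)+y$.

Fix an integer $m\ge2R/\epsilon'$ and set $y=(u_z(T_0)-u_{z'}(T_0))/m$. Follow $u_z$ by $m$ copies of $v$, and follow $u_{z'}$ by $m$ copies of $v_y$. The two resulting controls have the same final value, and they steer $z$ and $z'$ to $z_1$. Append to both the same linear piece of duration $1$, chosen so that the final value becomes $x$.

We obtain loop-regular controls $u,u'$ of duration $T=(m+1)T_0+1$ with $\Phi_T(z,u)=\Phi_T(z',u')$. Since $u'-u$ is a loop, (b) follows. ∎

### 3.2. Minorization for typical rough paths

Let $\mathcal A=\mathcal U_T^\circ$ if the derived condition holds at $z_*$, and $\mathcal A=\mathcal U_T$ otherwise. Take $T$ from the corresponding part of Lemma 3.2.

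**Lemma 3.3.** *Almost surely, $(z,z',\mathbf X^{[0,T]})$ is $\mathcal A$-joinable for all $z,z'\in K$.*

*Proof.* Write $\mathbf X=\mathbf X^{[0,T]}$. By (R3), the event $\|\mathbf X\|<1/j$ has positive probability. By Borell's inequality, almost surely some Cameron–Martin translate of $\mathbf X$ has norm less than $1/j$. Since $\mathcal U_T$ is dense in $\mathcal S_T$, there are almost surely $h_j\in\mathcal U_T$ with $\tau_{h_j}\mathbf X\to0$.

If $\mathcal A=\mathcal U_T$, the claim now follows from Lemma 3.2(a), since joinability is open and invariant under translation.

Otherwise, take $u$ from Lemma 3.2(b) with $x=X_T$. Then $\tau_{h_j+u}\mathbf X\to u$ and $(h_j+u)(T)\to0$. Subtracting from $h_j+u$ the linear path with the same final value gives loops $\ell_j$ with $\tau_{\ell_j}\mathbf X\to u$. We conclude in the same way. ∎

For $\mathcal C\subset\mathcal D_T$, write $\mathcal C^\delta=\{\tau_h\mathbf x:\mathbf x\in\mathcal C,\ [h]\le\delta\}$.

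**Proposition 3.4.** *Let $K$ be compact and $\varepsilon>0$. There are an integer $T$, a finite-dimensional $E\subset\mathcal A$, a compact $\mathcal C\subset\mathcal D_T$ with $\mathbb P(\mathbf X^{[0,T]}\notin\mathcal C)\le\varepsilon$, a number $\delta>0$ and an open set $G\supset\mathcal C^{2\delta}$ with the following property. For every nondegenerate Gaussian vector $\eta$ in $E$, there is $\alpha\in(0,1)$ such that*
$$\big\|\operatorname{Law}\Phi_T(z,\tau_\eta\mathbf y)-\operatorname{Law}\Phi_T(z',\tau_\eta\mathbf y)\big\|_{\rm TV}\le1-\alpha\qquad(z,z'\in K,\ \mathbf y\in G).$$

*Proof.* By inner regularity, choose $\mathcal C$ inside the set of full measure given by Lemma 3.3. The compact set $K\times K\times\mathcal C$ is covered by the open sets of $E'$-joinable triples, where $E'\subset\mathcal A$ is finite-dimensional. Take a finite subcover, let $E$ be the sum of the corresponding spaces, and give $E$ a Euclidean norm.

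Fix $(z,z',\mathbf x)\in K\times K\times\mathcal C$. Let $h,h'\in E$ join it, and let $z_1$ be the common endpoint. Let $\Pi$ be the orthogonal projection of $E$ onto the kernel of $D(z,\tau_h\mathbf x)|_E$. The map
$$v\mapsto\big(\Phi_T(y,\tau_{h+v}\mathbf y),\Pi v\big)$$
has invertible derivative at $v=0$ when $(y,\mathbf y)=(z,\mathbf x)$.

Apply the inverse function theorem with parameters. For all $(y,\mathbf y)$ near $(z,\mathbf x)$, this map sends an open subset of the unit ball diffeomorphically onto a fixed product $B(z_1,r)\times B(0,r)$, with uniformly bounded Jacobian determinant. Hence the image of Lebesgue measure on $B(h,1)\subset E$ under $v\mapsto\Phi_T(y,\tau_v\mathbf y)$ dominates a fixed positive multiple of Lebesgue measure on $B(z_1,r)$. The same argument applies near $(z',\mathbf x)$, with the same centre $z_1$.

The density of $\eta$ is bounded below on bounded sets. So the two laws overlap uniformly on a neighbourhood of $(z,z',\mathbf x)$, and this neighbourhood does not depend on $\eta$. Finitely many such neighbourhoods cover $K\times K\times G$ for some open $G\supset\mathcal C$. Finally, $\mathcal C^{2\delta}\subset G$ for small $\delta$, by (R1) and the compactness of $\mathcal C$. ∎

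## 4. Estimates on the noise

### 4.1. Splitting fractional Brownian motion

**Proposition 4.1.** *Let $E\subset\mathcal U_T$ be a finite-dimensional Euclidean space. There is $\varsigma_0>0$ with the following property. Let $\varsigma\le\varsigma_0$, $N\ge1$ and $L\ge2T$, and assume one of the conditions*

*(i) $H\ge\frac12$;  (ii) $E\subset\mathcal U_T^\circ$;  (iii) $H<\frac12$ and $N^{1-2H}\le L^{2H}$.*

*Then there is a process $Y$ such that*
$$Y+\sum_{k=1}^N\eta_k(\cdot-kL)\tag{4.1}$$
*is an fBm whenever the $\eta_k$ are i.i.d. with law $\mathcal N(0,\varsigma^2I_E)$ and independent of $Y$.*

*Proof.* Away from the origin, the Fourier transform of $|\xi|^{2H-1}$ is a multiple of $|s|^{-2H}$, and this multiple is zero if $H=\frac12$. Thus, for controls with separated time windows,
$$\langle h,\tilde h\rangle_{\mathcal H}=c'_H\iint\dot h(s)\cdot\dot{\tilde h}(u)\,|s-u|^{-2H}\,ds\,du,\qquad c'_{1/2}=0.$$
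For $v,w\in E$ and $k\ne l$, this gives
$$|\langle v(\cdot-kL),w(\cdot-lL)\rangle_{\mathcal H}|\le C|c_H'|\,|v||w|\,(L|k-l|)^{-2H}.$$
For loops, two integrations by parts improve the exponent to $-2H-2$. For $k=l$ the scalar product is at most $C|v||w|$.

In each of the three cases, the sum of these bounds over $l\le N$ is bounded uniformly in $k$, $N$ and $L$. In case (iii) this is because $\sum_{m\le N}(Lm)^{-2H}\le CN^{1-2H}L^{-2H}$. By Schur's test, the operator
$$S:E^N\to\mathcal H,\qquad S(v_1,\dots,v_N)=\varsigma\sum_kv_k(\cdot-kL),$$
has norm at most $1$ when $\varsigma\le\varsigma_0$.

Let $I(h)$ be the Paley–Wiener integral, so that $\mathbb E[I(h)X_s]=h(s)$ and $\mathbb EI(h)^2=\|h\|_{\mathcal H}^2$. Let $\zeta$ be a standard Gaussian vector in $E^N$, independent of $X$. Define $g\in E^N$ by
$$\langle g,v\rangle=I(Sv)+\langle(1-S^*S)^{1/2}\zeta,v\rangle.$$
Then $g$ is standard Gaussian, and
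$$\mathbb E[X_s\langle g,v\rangle]=(Sv)(s)=\mathbb E[(Sg)(s)\langle g,v\rangle].$$
So $Y=X-Sg$ is uncorrelated with $g$. The two are jointly Gaussian, hence independent. Take $\eta_k=\varsigma g_k$. ∎

### 4.2. Returns to a compact set

**Proposition 4.2.** *Under Assumptions 1 and 3, the laws of $(Z_m)_{m\in\mathbb N}$ are tight for every initial condition $\mu$. Every invariant measure $\pi$ satisfies $\pi(W>s)\le C\exp(-cs^{\kappa_1})$. Moreover, there are a compact set $K$ and $c>0$ such that, for all $\mu$ and all integers $N,L\ge1$,*
$$\mathbb P\big(\#\{1\le k\le N:Z_{kL}\notin K\}>N/8\big)\le\exp\big(-cN(NL)^{\kappa_1-1}\big)+\mu(W>cNL).\tag{4.2}$$

*Proof.* By (R1), there is $M'$ such that
$$f(\tau_h\mathbf x)\le M(1+\|\tau_h\mathbf x\|^2)\le M'(1+\|\mathbf x\|^2+[h]^2).$$
For $\lambda\ge2M'$, put
$$f_\lambda(\mathbf x)=\sup_{h\in\mathcal S_1}\{f(\tau_h\mathbf x)-\lambda[h]^2\}.$$
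This function is lower semicontinuous, and $f\le f_\lambda\le M'(1+\|\mathbf x\|^2)$. Only those $h$ with $[h]^2\le C(1+\|\mathbf x\|^2)/\lambda$ contribute to the supremum. By continuity, $f_\lambda\downarrow f$ as $\lambda\to\infty$. We can therefore fix $\lambda$ so that $\mathbb Ef_\lambda(\mathbf X^{[0,1]})=-3a<0$.

Write $\mathbf X^i=\mathbf X^{[i,i+1]}$ and define
$$S_m(\omega)=\sup_{j\le m}\Big\{M'\big(1+\|\mathbf X^{j-1}(\omega)\|^2\big)+\sum_{i=j}^{m-1}\big(f_\lambda(\mathbf X^i(\omega))+2a\big)\Big\}.$$
The increments of $X$ form a stationary Gaussian process with a spectral density, so they are ergodic. By the ergodic theorem, the stationary sequence $S_m(X)$ is almost surely finite. Choose $R$ with $\mathbb P(S_m(X)>R)\le\frac1{32}$.

For $h\in\mathcal H$, put
$$b_i=\lambda[h]^2_{[i,i+1]},\qquad P_m(h)=\max_{0\le j\le m}\sum_{i=j}^{m-1}(b_i-a).$$
Iterating (2.3) bounds $W(Z_m)$ by the largest of
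$$W(Z_0)+\sum_{0\le i<m}f(\mathbf X^i)\qquad\text{and}\qquad M(1+\|\mathbf X^j\|^2)+\sum_{j<i<m}f(\mathbf X^i),\quad0\le j<m.$$
Suppose that $X=\omega+h$ with $\omega\in\Omega_0$ and $h\in\mathcal H$. The first expression is then at most $W(Z_0)+S_m(\omega)-2am+\sum_{0\le i<m}b_i$. The others are at most $S_m(\omega)-2a(m-j-1)+\sum_{j\le i<m}b_i$. Hence
$$W(Z_m)\le(W(Z_0)-am)_++a+S_m(\omega)+P_m(h).\tag{4.3}$$

By Lemma 2.1,
$$P_m(h)\le\sup_{\ell\ge1}\big(C\ell^{1-\kappa_1}\|h\|^2_{\mathcal H}-a\ell\big)_+\le C\|h\|_{\mathcal H}^{2/\kappa_1}.$$
Applying (2.2) to the set $\{S_m\le R\}$ gives
$$\mathbb P\big(W(Z_m)>(W(Z_0)-am)_++a+R+Cr^{2/\kappa_1}\big)\le e^{-r^2/2}.$$
This proves tightness. Taking $\mu=\pi$ and letting $m\to\infty$ gives the tail bound.

For (4.2), let $K=\{W\le a+R\}$. We count the indices $k$ spoiled by each term of (4.3).

- If $W(Z_0)\le aNL/32$, then $W(Z_0)>akL$ for at most $N/32$ values of $k\geq1$.
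- Let $A$ be the set of $\omega\in\Omega_0$ such that $S_{kL}(\omega)>R$ for at most $N/16$ values of $k\le N$. By Markov's inequality, $\mathbb P(X\in A)\ge\frac12$.
- We have $P_0=0$ and $P_{m+1}=(P_m+b_m-a)_+$, so $P_{m+1}-P_m\le b_m-a\mathbf 1_{\{P_{m+1}>0\}}$. Summing over $m$ and using Lemma 2.1,
$$\#\{m\le NL:P_m>0\}\le a^{-1}\sum_{0\le i<NL}b_i\le C(NL)^{1-\kappa_1}\|h\|_{\mathcal H}^2.$$

The last count is at most $N/32$ if $\|h\|_{\mathcal H}^2\le r^2:=cN(NL)^{\kappa_1-1}$ with $c$ small. So if $X\in A+r\mathcal B$ and $W(Z_0)\le aNL/32$, then $Z_{kL}\notin K$ for at most $N/8$ indices. We conclude by (2.2). ∎

## 5. Convergence to equilibrium

### 5.1. The coupling

Fix initial conditions $\mu,\nu$, a compact set $K$ and $\varepsilon>0$. Take $T,E,\mathcal C,\delta,G$ from Proposition 3.4. Fix $\varsigma\le\varsigma_0$ so small that $\eta\sim\mathcal N(0,\varsigma^2I_E)$ satisfies $\mathbb P([\eta]>\delta)\le\varepsilon$. Let $\alpha$ be the corresponding constant.

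Given a large time $t$, set
$$L=\begin{cases}2T&\text{if }H\ge\frac12\text{ or the derived condition holds},\\ 2T\lceil t^{1-2H}\rceil&\text{otherwise},\end{cases}\qquad N=\lfloor t/L\rfloor-1.$$
Then $t/2\le NL\le t-T$. In the first case $N\asymp t$. In the second, $ct^{2H}\le N\le t^{2H}$, so that $N^{1-2H}\le L^{2H}$. Proposition 4.1 therefore applies and provides a process $Y$. Put $I_k=[kL,kL+T]$ and $\mathbf Y_k=\mathbf X^{I_k}(Y)$.

Given $Y$, draw $Z_0$ and $Z_0'$ from the conditional laws $\mu(\cdot\,|\,Y^-)$ and $\nu(\cdot\,|\,Y^-)$. We construct pairs $(\eta_k,\eta_k')$ in succession. The noises $X,X'$ are defined from them by (4.1), with the same $Y$, and $Z,Z'$ are the corresponding solutions.

Let $\mathcal F_k$ be generated by $Y,Z_0,Z_0'$ and the first $k$ pairs. Then $Z_{kL}$ and $Z'_{kL}$ are $\mathcal F_{k-1}$-measurable. All perturbations other than the $k$th are constant on $I_k$, so
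$$Z_{kL+T}=\Phi_T(Z_{kL},\tau_{\eta_k}\mathbf Y_k),\qquad Z'_{kL+T}=\Phi_T(Z'_{kL},\tau_{\eta'_k}\mathbf Y_k).$$

Call $k$ *good* if $Z_{kL},Z'_{kL}\in K$ and $\mathbf Y_k\in G$. Conditionally on $\mathcal F_{k-1}$, we give each of $\eta_k,\eta_k'$ the law $\mathcal N(0,\varsigma^2I_E)$, and couple them as follows.

- If $k$ is good and $Z_{kL}\ne Z'_{kL}$, take a maximal coupling of the laws of $Z_{kL+T}$ and $Z'_{kL+T}$. Then draw $\eta_k$ and $\eta'_k$ from their conditional laws given these values. This can be done measurably in the parameters. By Proposition 3.4, the two solutions meet with conditional probability at least $\alpha$.
- Otherwise, take $\eta'_k=\eta_k$.

The $\eta_k$ are i.i.d. and independent of $(Y,Z_0)$, and $X^-=Y^-$. Hence $X$ is an fBm and $Z$ is the solution with initial condition $\mu$. The same holds for $X'$, $Z'$ and $\nu$.

Once $Z$ and $Z'$ have met at a time $kL+T$, the two noises have the same increments forever after, so the solutions stay together. Let $n_k$ be the number of good indices up to $k$. Then
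$$\mathbf 1_{\{Z_{kL+T}\ne Z'_{kL+T}\}}(1-\alpha)^{-n_k}$$
is a supermartingale with expectation at most $1$. Writing $B=N-n_N$, we obtain
$$\Delta_t(\mu,\nu)\le(1-\alpha)^{N/2}+\mathbb P(B>N/2).\tag{5.1}$$

Since $\mathbf Y_k=\tau_{-\eta_k}\mathbf X^{I_k}$ and $\mathcal C^{2\delta}\subset G$, we have $B\le B_1+B_1'+B_2+B_3$. These four variables count the indices $k\le N$ for which, respectively,
$$Z_{kL}\notin K,\qquad Z'_{kL}\notin K,\qquad\mathbf X^{I_k}\notin\mathcal C^\delta,\qquad[\eta_k]>\delta.$$

### 5.2. Proof of Theorem 1.1

Suppose that the solutions started from $\mu$ and $\nu$ are both tight along integer times. Given $\varepsilon$, choose $K$ such that each lies in $K$ with probability at least $1-\varepsilon$ at every integer time. Then $\mathbb EB\le4\varepsilon N$, and (5.1) gives $\limsup_t\Delta_t(\mu,\nu)\le8\varepsilon$. Hence
$$\Delta_t(\mu,\nu)\to0.\tag{5.2}$$

Suppose now that $\mu$ and $\nu$ are invariant, or merely invariant at integer times as in [HP2]. Then (5.2) gives $\Delta_0(\mu,\nu)=0$. So, for each integer $m$, the law of $(Z_m,(\theta_mX)|_{[-m,0]})$ is the same under both measures. By invariance, $\mu=\nu$.

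Next, let $\mu$ be any initial condition whose solution is tight along integer times. By the continuity of $\Phi$, the family $(\mu_s)_{s\ge0}$ is tight. Let $\pi$ be a weak limit point of $t^{-1}\int_0^t\mu_s\,ds$ as $t\to\infty$. It is an initial condition, and we check that it is invariant.

For bounded continuous $F$, we have $\mu_{t+s}(F)=\mu_t(Q_sF)$, where
$$Q_sF(z,w)=\mathbb E\big[F(\Phi_s(z,\mathbf X),(\theta_sX)^-)\,\big|\,X^-=w\big].$$
This function is bounded, continuous in $z$ and measurable in $w$. By Lusin's theorem, applied to $w\mapsto Q_sF(\cdot,w)\in C(\mathbb R^n)$, it is jointly continuous on $\mathbb R^n\times A$ for compact sets $A$ of probability arbitrarily close to $1$. All our measures have the same $w$-marginal, so the integrals of $Q_sF$ pass to the weak limit. Thus $\pi(Q_sF)=\pi(F)$.

By (5.2), $\Delta_t(\mu,\pi)\to0$. Conversely, this convergence clearly implies tightness. ∎

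### 5.3. Proof of Theorem 1.2

Existence and uniqueness of $\pi$ follow from Theorem 1.1 and Proposition 4.2. Run the coupling with $\nu=\pi$, with $\varepsilon=\frac1{32}$, and with the set $K$ of Proposition 4.2, which does not depend on $N$ or $L$.

For the value of $\kappa$ in the statement, our choice of $N$ and $L$ gives
$$\min\big\{N,\ N^{\kappa_1},\ N(NL)^{\kappa_1-1}\big\}\ge ct^\kappa.$$
Indeed, if $H\le\frac12$ then $\kappa_1=1$ and $N\asymp t^\kappa$. If $H>\frac12$ then $N\asymp t$ and $\kappa=\kappa_1$.

By (4.2) and the tail bound on $\pi$,
$$\mathbb P(B_1>N/8)+\mathbb P(B_1'>N/8)\le Ce^{-ct^\kappa}+\mu(W>ct).$$
Since the $\eta_k$ are independent, Hoeffding's inequality gives $\mathbb P(B_3>N/8)\le e^{-cN}$.

To bound $B_2$, let $A$ be the set of $\omega\in\Omega_0$ such that $\mathbf X^{I_k}(\omega)\notin\mathcal C$ for at most $N/16$ indices $k\leq N$. By Markov's inequality, $\mathbb P(X\in A)\ge\frac12$. If $X=\omega+h$ with $\omega\in A$, then Lemma 2.1 gives
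$$B_2\le\frac N{16}+\delta^{-2}\sum_{k}[h]_{I_k}^2\le\frac N{16}+CN^{1-\kappa_1}\|h\|_{\mathcal H}^2.$$
So (2.2) yields $\mathbb P(B_2>N/8)\le\exp(-cN^{\kappa_1})$.

Inserting these bounds into (5.1) proves (1.2) for large $t$. Enlarging $C$ covers the remaining times. ∎

## 6. Examples

### 6.1. Elliptic equations: proof of Theorem 1.3(a)

We first prove (2.4) by a flow transformation, as in [RS]. For $\gamma>\frac13$, a bound of this kind is in [DPT].

Fix a small $\epsilon>0$ and cut $[0,1]$ into at most $C_\epsilon(1+\|\mathbf x\|)^{1/\gamma}$ intervals. We can do this so that, on each interval, the flow $\psi$ of the equation without drift satisfies $|\psi_t(y)-y|+|D\psi_t(y)^{-1}-I|\le\epsilon$ for all $y$. On such an interval, $Z_t=\psi_t(y_t)$ with $\dot y=D\psi_t(y)^{-1}V_0(\psi_t(y))$. Hence
$$\langle y,\dot y\rangle\le C-c|\psi_t(y)|^2+C\epsilon(1+|y|)^2\le C'-c'|y|^2.$$
This excludes explosion. Combining the intervals gives
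$$|\Phi_1(z,\mathbf x)|\le e^{-c'}|z|+C(1+\|\mathbf x\|)^{1/\gamma}.$$
So (2.4) holds with $\mathcal E=1+|z|$. This step does not use ellipticity.

By ellipticity, every point can be approached from every other. It remains to find one point where the derived condition holds. Put $F_a=V_0+\sum_ia_iV_i$. For small $a$, this field points inward on a fixed large sphere, so it has a zero by Brouwer's theorem.

The map $(z,a)\mapsto F_a(z)$ is a submersion. By Sard's theorem, $0$ is a regular value of $F_a$ for almost every $a$. So there are $a$ and $z_*$ such that $F_a(z_*)=0$ and $DF_a(z_*)$ is invertible. The vectors $[V_i,F_a](z_*)=DF_a(z_*)V_i(z_*)$ then span $\mathbb R^n$, and each is a linear combination of elements of $\mathcal V_1$ at $z_*$. Theorem 1.2 and Remark 2 conclude the proof. ∎

### 6.2. Additive noise: proof of Theorem 1.3(b)

By (1.3), the path $y=Z-\sigma x$ satisfies
$$\langle y,\dot y\rangle\le C_1-C_2|y|^2+|y|\,|b(\sigma x)|.$$
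This excludes explosion and gives (2.4) with $\mathcal E=1+|z|$. Iterating (2.4) shows that every invariant measure has a finite first moment.

By the theorems of Brouwer and Sard, as above, there is a point $z_*$ at which $A=Db(z_*)$ is invertible. (Sard's theorem holds for $C^1$ maps of $\mathbb R^n$ to itself.) The control with constant velocity $-\sigma^{-1}b(z_*)$ keeps the solution at $z_*$. It is loop-regular, because for a loop $h$ the derivative (2.1) equals $A\int_0^te^{A(t-s)}\sigma h_s\,ds$.

This gives the conclusion of Lemma 3.1, which is the only place where more than one derivative of $b$ was used. So Theorem 1.2 holds with $\kappa=\kappa_1$. This gives $\pi$ for every $H$ and settles the case $H\le\frac12$.

For $H>\frac12$, we use a minorization that is uniform in $Y$. Choose $T\le1$ with $\exp(T\|Db\|_\infty)\le\frac32$. Let $E$ consist of the paths $h_v(s)=\sigma^{-1}vs/T$ on $[0,T]$, and identify $h_v$ with $v\in\mathbb R^n$. For any driving path $y$, set $\Psi_z(v)=\Phi_T(z,y+h_v)$.

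By (2.1), $\|D\Psi_z-I\|\le\frac12$. So $\Psi_z$ is a diffeomorphism of $\mathbb R^n$ with Lipschitz constant $\frac32$, and its inverse has Lipschitz constant $2$. Also $|\Psi_z(v)-\Psi_{z'}(v)|\le\frac32|z-z'|$.

Put $R^2=1+C_1/C_2$ and $\varrho=2+3R$. If $|z-z'|\le R$, then both $\Psi_z$ and $\Psi_{z'}$ map $B(0,\varrho)$ onto sets containing $B(\Psi_z(0),1)$. The two images of the uniform law on $B(0,\varrho)$ therefore overlap by at least $(2/(3\varrho))^n$.

Write $\mathcal N(0,\varsigma_0^2I)$ as a mixture of this uniform law, with some weight $\beta>0$, and a remainder. Couple $\eta_k,\eta'_k$ so that they are equal on the remainder and their images are maximally coupled on the uniform part. Starting at distance at most $R$, the two solutions then meet with probability at least $\alpha=\beta(2/(3\varrho))^n$. In every case they end the window at distance at most $R'=\frac32R+3\varrho$.

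While the noises have the same increments, (1.3) gives
$$|Z_{s+u}-Z'_{s+u}|^2\le e^{-2C_2u}|Z_s-Z_s'|^2+C_1/C_2.$$
Choose $L\ge2T$ with $e^{-C_2(L-T)}R'\le1$. After each failed attempt, the distance is back below $R$ by the start of the next window.

Apply Proposition 4.1(i). Take $\eta_k=\eta_k'$ before time $t/2$, and attempt to couple in every window contained in $[t/2,t]$, until the solutions meet. This yields
$$\Delta_t(\mu,\pi)\le(1-\alpha)^{ct}+\mathbb P\big(|Z_0-Z_0'|>e^{C_2t/2}\big)\le Ce^{-c't}$$
for large $t$. ∎

### 6.3. The fractional Langevin equation

Consider the hypoelliptic example of [HP2, Section 7.3],
$$dq=p\,dt,\qquad dp=-\nabla U(q)\,dt-p\,dt+dX.$$
Here $U$ is smooth with bounded Hessian, and $\min\{U(q),\langle q,\nabla U(q)\rangle\}\ge c|q|^2-C$.

For small $\epsilon$ and large $C_0$, the function $\mathcal E=\frac12|p|^2+U(q)+\epsilon\langle q,p\rangle+C_0$ is comparable to $1+|q|^2+|p|^2$. Along $(q,p-x)$ it satisfies $\dot{\mathcal E}\le-c\mathcal E+C(1+|x|^2)$, which gives (2.4). Every point is accessible, since $q$ can be made to follow any smooth path.

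Up to sign, the first two brackets of $(0,e_i)$ with $V_0$ are $(e_i,-e_i)$ and $(-e_i,e_i-\nabla^2U\,e_i)$. They span wherever $\nabla^2U$ is invertible, and such a point exists by the theorems of Brouwer and Sard. So, for every $H\in(0,1)$, solutions with a finite moment converge at rate $\exp(-ct^{\kappa_1})$.

### 6.4. Lower bounds: proof of Theorem 1.4

*(a)* Identify $\mathbb R^2$ with $\mathbb C$ and let $\mathbb A=\{1\le|z|\le3\}$. Set
$$V_0=\frac{4-|z|^2}{4+|z|^2}\,z,\qquad V_1=\chi_1(z)\,iz,\qquad V_2=\chi_2(z)\,z,\qquad V_3=\chi_3(z).$$
The $\chi_j$ are real, smooth and compactly supported. We take $\chi_1=1$ on $\mathbb A$; $\chi_2$ supported in the interior of $\mathbb A$ with $\chi_2(2)\ne0$; and $\chi_3$ supported in $\{|z|<1\}$ with $\chi_3(0)\neq0$.

Assumptions 1 and 3 hold by the first step of Section 6.1. Assumption 2 holds at $z_*=2$. Indeed, $V_1$ and $V_2$ span there, and we can leave the origin with $V_3$, drift towards the circle $|z|=2$, and rotate with $V_1$.

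The annulus $\mathbb A$ is invariant, and on it $\arg Z_t=\arg Z_0+X_t^1$. For $Z_0=\pm2$ we get $\mathbb E\cos(\arg Z_t)=\pm e^{-t^{2H}/2}$, which proves (a).

For (b) and (c), we use equations $dZ=b(Z)\,dt+dX$ on $\mathbb R$. Solutions with $Z_0\le Z_0'$ and the same noise remain ordered. Hence, for every $y$,
$$\Delta_t(\mu,\nu)\ge\mathbb P(Z_t\le y<Z'_t).\tag{6.1}$$
By scaling, the control $h^t(s)=\min(s_+,t)$ has $\|h^t\|^2_{\mathcal H}=Ct^{2-2H}$. The Cameron–Martin formula and the Cauchy–Schwarz inequality then give
$$\mathbb P(X\in A+\lambda h^t)\ge\mathbb P(X\in A)^2\exp(-C\lambda^2t^{2-2H}).\tag{6.2}$$

*(b)* Take $b$ smooth with $|b|\le1$ and $b(z)=-\operatorname{sgn}z$ for $|z|\ge1$. Then
$$|\Phi_1(z,x)|\le\max\{|z|-1+|x_1|,\ 3+2\|x\|_\infty\}.$$
Since $\mathbb E|X_1|<1$, Assumption 3 holds with $W=|z|$. The derived condition holds wherever $b'\neq0$.

Choose $R$ so that $A=\{\omega:|\omega_s|\le R+s\text{ for all }s\ge0\}$ has probability at least $\frac12$. Start from $Z_0=R+1$ and $Z_0'=R+2$. If $X=\omega+2h^t$ with $\omega\in A$, then $Z_s=R+1+s+\omega_s\ge1$ and $Z'_s=Z_s+1$ on $[0,t]$. Integrate (6.1) over $y\in[1,2R+2+2t]$ and use (6.2). This gives $\Delta_t(\mu,\nu)\ge ct^{-1}\exp(-Ct^{2-2H})$, which proves (b).

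*(c)* Let $\chi\ge0$ be smooth, supported in $(-\frac12,\frac12)$ and equal to $1$ on $[-\frac14,\frac14]$. Put
$$b(z)=-z-\sum_{j\ge1}4^j\chi(4^{-j}z-2).$$
Then $b'$ is bounded and $zb(z)\le-z^2$. Take $Z_0=2\cdot4^J$ and $Z_0'=3\cdot4^J$, where $J$ is independent of $X$ and $\mathbb P(J=j)$ is proportional to $e^{-4^j}$.

Let $U_s(\omega)=\int_0^se^{-(s-r)}d\omega_r$. The suprema of $|U(X)|$ over unit intervals have uniformly Gaussian tails. So there is $j$ with $4^j\asymp\sqrt{\log t}$ such that $A=\{\sup_{s\le t}|U_s|\le4^{j-1}\}$ has probability at least $\frac12$.

Suppose that $J=j$ and $X=\omega+3\cdot4^jh^t$ with $\omega\in A$. Substituting into the equation shows that $Z_s=2\cdot4^j+U_s(\omega)$ and $Z'_s=3\cdot4^j+U_s(\omega)$ on $[0,t]$. By (6.1) with $y=\frac52\cdot4^j$, and by (6.2),
$$\Delta_t(\mu,\nu)\ge c\exp\big(-4^j-C16^jt^{2-2H}\big)\ge\exp(-C't^{2-2H}\log t).$$

*(d)* For $Z_0=0$ and $Z_0=1$, the laws of $Z_t$ are Gaussian. They have the same variance, which is bounded in $t$, and their means differ by $e^{-t}$. ∎
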